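\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\grk}{\operatorname{grk}}
\newcommand{\Ork}{\operatorname{Ork}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ps}{\mathbb{P}}
\newcommand{\Span}[1]{\left\langle #1\right\rangle}

\begin{document}
\title{The Maximum Waring Rank in Many Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $d\ge 60$ and let $N=\binom{n+d-1}{d}$. The main result is that, for all sufficiently large $n$, every complex form of degree $d$ in $n$ variables is a sum of $\lfloor N/n\rfloor+1$ powers of linear forms. Hence the maximum Waring rank is exactly the generic rank whenever $n$ is large and does not divide $N$, for instance when $n$ is a large multiple of $d!$. In the same cases the maximum open rank is exactly the generic rank plus one. When $n$ divides $N$, each of the two maxima is determined up to one.\\
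Keywords: power sum, Waring rank, maximum rank, generic rank, open rank.\\
MSC 2020: 14N07, 15A69, 15A72.
\end{abstract}

\section{Introduction}

The \emph{(Waring) rank} $\rk f$ of a complex form $f$ of degree $d$ in $n$ variables is the least length $r$ of a decomposition
\[
f=z_1^d+\cdots+z_r^d
\]
into powers of linear forms. Let $N:=\binom{n+d-1}{d}$ be the number of coefficients of $f$. By the Alexander--Hirschowitz theorem \cite{AH}, for $d\ge5$ a general form has rank
\[
\grk(n,d)=\lceil N/n\rceil .
\]
The analogue of the arithmetic Waring problem asks instead for the maximum $\rk(n,d)$ of the ranks of all forms. For $n,d\ge3$ the known values are $\rk(3,3)=5$, $\rk(3,4)=7$, $\rk(3,5)=10$ and $\rk(4,3)=7$, and all four exceed the generic rank. The maximum also exceeds the generic rank for ternary forms of every degree $d\ge3$, where it is $d^2/4+O(d)$ \cite{D}, and for quaternary forms of odd degree \cite{BuT}. Whether this happens in more variables is recorded as an open question in \cite[Section~4]{BHMT}.

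Upper bounds were obtained by induction on $n$ and $d$ in \cite{BBS}, \cite{J} and \cite{BD}. The induction works with the \emph{open rank} $\Ork f$, the least length that can be achieved with the $z_i$ outside any given proper closed subset of projective space. Its maximum over the forms that essentially depend on $n$ variables is denoted by $\Ork(n,d)$. Ballico and De Paris \cite{BD} proved that $\Ork(3,4)=8=\rk(3,4)+1$, so the two maxima can differ. Blekherman and Teitler \cite{BT} found the bound $\rk(n,d)\le2\grk(n,d)$, which \cite{BHMT} lowers by one or two; we know of no better general bound for forms. For three-way tensors, Buczy\'nski and Micha{\l}ek \cite{BM} have recently proved that the ratio of maximum to generic rank tends to one as the dimensions grow in fixed proportions.

In this paper we obtain exact values. For every $d\ge60$ and all sufficiently large $n$, we show in Theorem~\ref{Main} that $\rk(n,d)\le\lfloor N/n\rfloor+1$, and that
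\[
\rk(n,d)=\grk(n,d),\qquad \Ork(n,d)=\grk(n,d)+1\qquad\text{if } n\nmid N .
\]
Since
\begin{equation}\label{Frac}
\frac Nn=\frac1d\binom{n+d-1}{d-1}=\frac1d\prod_{i=1}^{d-1}\left(1+\frac ni\right),
\end{equation}
the condition $n\nmid N$ holds for all multiples of $d!$, and for prime $d$ it holds precisely for the multiples of $d$. So the question in \cite{BHMT} has a negative answer for infinitely many $n$ in each degree $d\ge60$. When $n\mid N$ we do not decide between the two remaining values $\grk(n,d)$ and $\grk(n,d)+1$.

The argument of \cite{BM} uses a decomposition of zero at which the differential of the sum map is surjective. For forms, such a decomposition has length at least $N/n+n$, because $\GL_n$ acts on it freely. We use shorter decompositions of zero. They yield a linear space $T$ of codimension at most $n^2$, and a form $f$ has a decomposition of the same length as soon as its orbit meets $T$ transversally. The difficulty is that fewer than $n$ parameters are spare, so $T$ cannot be chosen generically.

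We replace generic parameters by large integers, which are encoded in the combinatorial structure of the decomposition and use up no parameters. This is the purpose of Section~\ref{Car}. Section~\ref{Tra} shows how to fill almost all of the space of forms with tangent spaces whose positions depend on few such integers. Section~\ref{Max} combines the two, and treats forms with a large stabilizer by means of fast matrix multiplication. Encoding computations in decompositions is familiar from hardness results such as \cite{H}, and replacing generic points by integer points is a standard device in algebraic complexity (see \cite{HS}). Other borrowed ideas are credited where they are used.

\section{Preparation}

We work over $\C$, with $d\ge60$ fixed. Forms have degree $d$ unless otherwise stated, and implied constants may depend on $d$. We fix $\zeta$ with $\zeta^d=-1$. The elements of a vector space $V$ are regarded as linear forms, and $S^jV$ is the space of forms of degree $j$. For $U\subseteq S^{d-1}V$, the span of all products $uv$ with $u\in U$, $v\in V$ is denoted by $UV$. The tangent space to the $\GL(V)$-orbit of $f$ is denoted by $\gl f$, and $s(f):=(\dim V)^2-\dim\gl f$ is the dimension of the stabilizer. A sum of forms in disjoint sets of variables is written $\Phi\oplus\Psi$.

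A decomposition $f=\sum z_i^d$ is \emph{regular} if $\sum z_i^{d-1}V=S^dV$, that is, if the sum map is a submersion there. A general form has a regular decomposition of length $\grk(\dim V,d)$. Every form is a sum of two general ones, so it has a regular decomposition of twice that length \cite{BT}.

Suppose that a regular decomposition of $f$ of length $k_0$ is given, and let $k>k_0$. The points of $(\C\times V)^k$ at which $(\lambda_i,z_i)_i\mapsto\sum\lambda_iz_i^d$ has value $f$ and is a submersion form a smooth variety. Its \emph{initial points} consist of the given decomposition, with $\lambda_i=1$, followed by arbitrary pairs $(0,z_i)$. Let $Y_k$ be the connected component containing them. It is irreducible.

\begin{lemma}\label{Sym}
The variety $Y_k$ is invariant under permutations of the $k$ pairs. Consequently, $\Ork f\le k_0+1$.
\end{lemma}
\begin{proof}
Let $i\le k_0<j$ and take an initial point with $z_j=z_i$. The path $\lambda_i=1-\theta$, $\lambda_j=\theta$ stays in $Y_k$ and exchanges the two pairs. These transpositions generate the symmetric group. The last vector $z_k$ takes all values on $Y_k$, and $\lambda_1$ is not identically zero. By symmetry, at a general point of $Y_{k_0+1}$ all $\lambda_i$ are nonzero and all $z_i$ avoid a given proper closed set.
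\end{proof}

\begin{definition}
A polynomial map $\C^M\to S^dV$ has \emph{cost at most $k$} if it is a locally uniform limit of maps $z_1^d+\cdots+z_k^d$, where the $z_i:\C^M\to V$ are polynomial.
\end{definition}

Cost is subadditive. It does not increase under limits, multiplication by scalars, or polynomial substitutions in the source. We shall use the following consequence of the inverse function theorem: if a holomorphic map takes a value at a point where it is a submersion, then every sufficiently close holomorphic map does the same at a nearby point.

\begin{lemma}\label{Cost}
Let $\phi$ have cost at most $k$, let $\phi(x_0)=0$, and let $T$ be a subspace of the image of the differential of $\phi$ at $x_0$. If $f\in T$ and $T+\gl f=S^dV$, then $f$ has a regular decomposition of length $k$.
\end{lemma}
\begin{proof}
The differential is the limit of $\varepsilon^{-1}\phi(x_0+\varepsilon x)$, so the inclusion of $T$ has cost at most $k$. Hence so has the map $\End V\times T\to S^dV$, $(g,t)\mapsto gt$. This map is a submersion at $(1,f)$, and we apply the fact just recalled to an approximating sum of $k$ powers.
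\end{proof}

The next notion expresses that a form in $e$ variables can be used as a summand at cost $e$, once a certain linear space has been paid for.

\begin{definition}
A \emph{carrier} is a pair $(B,U)$, where $B$ is a vector space and $U\subseteq S^{d-1}B$ is a subspace containing the $(d-1)$-th powers of a basis of $B$. It \emph{carries} a form $\Psi(x_1,\dots,x_e)$ if, for every $V\supseteq B$, the map
\[
UV\times V^e\to S^dV,\qquad(t,v)\mapsto t+\Psi(v_1,\dots,v_e)
\]
has cost at most $\dim U+\dim B+e$.
\end{definition}

For $U\subseteq S^{d-1}B$, let $\sigma(U)$ be the dimension of the space of linear syzygies, that is, of the kernel of $U\otimes B\to S^dB$. It does not change when $B$ is enlarged, so
\[
\dim UV=\dim U\cdot\dim V-\sigma(U).
\]
The carrier $(0,0)$ carries $x_1^d+\cdots+x_e^d$. If $(B,U)$ carries $\Phi$ and $(B',U')$ carries $\Psi$, then $(B\oplus B',U\oplus U')$ carries $\Phi\oplus\Psi$. Comparing bidegrees gives $\sigma(U\oplus U')=\sigma(U)+\sigma(U')$.

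\begin{lemma}\label{Step}
Let $(B,U)$ carry $\Phi(x_1,\dots,x_e)$ and let $(B',U')$ be a carrier. Let $y_1,\dots,y_e\in B'$, and let $\alpha_1,\dots,\alpha_e$ be linear forms in $e'$ new variables. Suppose that:
\begin{itemize}
\item $\Phi(y_1+\alpha_1,\dots,y_e+\alpha_e)$ is a form $\Psi$ in the new variables only,
\item $U'$ is spanned by the forms $(\partial_i\Phi)(y)$,
\item $e\le\dim U'+\dim B'+e'$.
\end{itemize}
Then $(B\oplus B',U\oplus U')$ carries $\Psi$.
\end{lemma}
\begin{proof}
For $t\in UV$, $v\in V^{e'}$ and $w\in V^e$ we have
\[
\lim_{\varepsilon\to0}\varepsilon^{-d}\left(\varepsilon^dt+\Phi\bigl(y+\varepsilon\alpha(v)+\varepsilon^dw\bigr)\right)=t+\Psi(v)+\sum_i(\partial_i\Phi)(y)\,w_i .
\]
The limit has cost at most $\dim U+\dim B+e$, and its last term is a linear map onto $U'V$.
\end{proof}

We call a finite spanning set $\Gamma$ of nonzero vectors of a space $E$ \emph{free} if the subspaces $\gamma^{d-2}E$, $\gamma\in\Gamma$, are independent. For instance, a basis is free. Given a space $A$, the maps $\iota_\gamma:A\to A\otimes E$, $y\mapsto y\otimes\gamma$, extend to forms. For $F\in S^dA$ and $U\subseteq S^{d-1}A$ we set
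\[
F^\Gamma:=\sum_{\gamma\in\Gamma}\iota_\gamma F,\qquad U^\Gamma:=\sum_{\gamma\in\Gamma}\iota_\gamma U .
\]

\begin{lemma}\label{Segre}
If $\Gamma\subset E$ is free and $(A,U)$ is a carrier with $\sigma(U)=0$, then $(A\otimes E,U^\Gamma)$ is a carrier with $\dim U^\Gamma=|\Gamma|\dim U$ and $\sigma(U^\Gamma)=0$.
\end{lemma}
\begin{proof}
It suffices to show that the spaces $S^{d-1}(A\otimes\gamma)\cdot(A\otimes E)$ are independent. Let $\sum P_\gamma=0$ be a relation and let $\partial$ be any first order derivative. For $l\in A^*$, the substitution $y\otimes u\mapsto l(y)u$ maps $\partial P_\gamma$ into $\gamma^{d-2}E$. By freeness, each $\partial P_\gamma$ vanishes at all points $l\otimes\eta\in A^*\otimes E^*$.

Fix $\gamma$ and write $E=\Span\gamma\oplus E'$ and $P_\gamma=P_0+\sum P_iw_i$, where the $w_i$ are a basis of $A\otimes E'$ and $P_0$ and the $P_i$ involve only $A\otimes\gamma$. Taking $\eta(\gamma)=1$ and $\eta(E')=0$, we find that the $P_i$ and all derivatives of $P_0$ vanish identically.
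\end{proof}

We need large free sets whose power sum is a sparse form.

\begin{example}\label{Orbit}
Let $a\ge2$ and $e=d-4$. Let $E_a$ have a basis consisting of $x_0$ and the $x_{ij}$ with $1\le i\le e$ and $0\ne j\in\mathbb Z/a$. We also write $x_{i0}:=x_0$. For each $e$-tuple $\omega$ of $a$-th roots of unity put
\[
\gamma_\omega:=x_0+\sum_{i}\sum_{j\ne0}\omega_i^jx_{ij}.
\]
The coefficient of a variable $x$ is a character $\chi_x(\omega)$. These characters are distinct, so the $\gamma_\omega$ span $E_a$.

To check freeness, let $\sum\gamma_\omega^{d-2}\xi_\omega=0$, and let $\xi_{\omega,x}$ be the coordinates of $\xi_\omega$. Fix a character $\chi(\omega)=\prod\omega_i^{j_i}$ and put $\eta(x):=\sum_\omega\chi(\omega)\chi_x(\omega)^{-1}\xi_{\omega,x}$. The relation says that the values of $\eta$ on the $d-1$ factors of any monomial of character $\chi$ add up to zero. Apply this to
\[
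x_{1j_1}\cdots x_{ej_e}\cdot x_{ij}\,x_{ij'}\,x_{i,-j-j'}
\]
and sum over $j'$. We find that $\eta(x_{ij})$ does not depend on $j$, so it equals $\eta(x_0)$. Hence $\eta=0$. Since $\chi$ is arbitrary, all $\xi_\omega$ vanish.

Multiply each $\gamma_\omega$ by a $d$-th root of $a^{-e}(\omega_1\cdots\omega_e)^{-1}$, and call the resulting free set $\Gamma_a$. Then $G_a:=\sum_{\gamma\in\Gamma_a}\gamma^d$ is the sum of the monomials of character $\omega_1\cdots\omega_e$, each with its multinomial coefficient. In such a monomial every first index $i$ occurs, and the second indices satisfy $e$ independent congruences. Thus
\[
\dim E_a\le da,\qquad|\Gamma_a|=a^{d-4},
\]
and $G_a$ has $O(a^4)$ monomials, with coefficients in a finite set independent of $a$.
\end{example}

\section{One Carrier for Many Forms}\label{Car}

The goal of this section is a single carrier, with small $\dim B$ and $\sigma(U)$, for all forms that have a moderately short description. We begin with one form at a time. The identity below is built from alternating sums over the vertices of cubes, as in Prouhet's construction of equal power sums.

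\begin{lemma}\label{Gate}
For every form $\Psi(x_1,\dots,x_e)$ there are a carrier $(A,U)$, vectors $y_1,\dots,y_k\in A$ and linear forms $\alpha_1,\dots,\alpha_k$ in $x_1,\dots,x_e$ such that
\[
\sum_i(y_i+\alpha_i)^d=\sum_iy_i^d+\Psi,\qquad U=\Span{y_1^{d-1},\dots,y_k^{d-1}},
\]
$\dim U\ge k-e$ and $\sigma(U)=0$.
\end{lemma}
\begin{proof}
Write $\Psi=\beta_1^d+\cdots+\beta_h^d$, with each $\beta_p$ listed at least twice. The image $D\subset\C^h$ of the linear map $(\beta_1,\dots,\beta_h)$ has dimension at most $e$ and contains no coordinate vector.

Put $\rho:=6d$ and $I:=\{1,\dots,(d-1)\rho\}$. Below, $S$ and $S_i$ denote nonempty subsets of $I$ with at most $\rho$ elements. We call $S$ \emph{short} if $|S|<\rho$. For each $S$ take a space $A_S$ spanned by nonzero vectors $v_{1,S},\dots,v_{h,S}$, as follows:
\begin{itemize}
\item if $S$ is short, they are linearly independent;
\item if $|S|=\rho$ and $1\notin S$, they are all equal;
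\item if $|S|=\rho$ and $1\in S$, they are the images of the coordinate vectors in a copy of $\C^h/D$.
\end{itemize}
Let $A:=\bigoplus_SA_S$. For $\emptyset\ne R\subseteq I$ and $j\ge1$ put
\[
y_{p,R}:=\sum_{S\subseteq R}v_{p,S},\qquad m^{(j)}_{p,R}:=\sum_{S_1\cup\dots\cup S_j=R}v_{p,S_1}\cdots v_{p,S_j},
\]
so that $y_{p,R}^j=\sum_{R'\subseteq R}m^{(j)}_{p,R'}$. We abbreviate $m_{p,R}:=m^{(d-1)}_{p,R}$.

The sum $\sum_R(-1)^{|R|+1}y_{p,R}^j$ equals $1$ for $j=0$ and $(-1)^{|I|+1}m^{(j)}_{p,I}$ for $j\ge1$. The latter vanishes for $j<d-1$. For $j=d-1$ only partitions of $I$ into sets of size $\rho$ contribute, and exactly one part contains $1$. Hence $\sum_pc_pm_{p,I}=0$ for all $c\in D$, and therefore
\[
\sum_{p,R}(-1)^{|R|+1}(y_{p,R}+\beta_p)^d=\sum_{p,R}(-1)^{|R|+1}y_{p,R}^d+\Psi .
\]
Absorbing the signs by means of $\zeta$ gives the required identity.

Let $P$ index a set of coordinate vectors that gives a basis of $\C^h/D$. By M\"obius inversion the $y_{p,R}$ span $A$, and $U$ is spanned by the $k-\dim D$ forms $m_{p,R}$ with $R\ne I$ or $p\in P$. It remains to prove that these forms have no linear syzygy. Suppose that
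\[
\sum_{p,R}m_{p,R}\,\xi_{p,R}=0,\qquad\xi_{p,R}\in A,\qquad\xi_{p,I}=0\text{ for }p\notin P .
\]
Differentiating along functionals $w_i\in A_{S_i}^*$, $i=1,\dots,d$, we get
\begin{equation}\label{Pol}
\sum_{i=1}^d\sum_pw_i(\xi_{p,R_i})\prod_{j\ne i}w_j(v_{p,S_j})=0,\qquad R_i:=\bigcup_{j\ne i}S_j .
\end{equation}

Call a nonempty set $R$ \emph{small} if $|R|\le(d-1)(\rho-2)$. Given $R$ and $S$, deal the elements of $R$ cyclically into sets $S_1,\dots,S_{d-1}$, beginning with those outside $S$. If $|R|<d-1$, repeat elements so that all these sets are singletons. Put $S_d:=S$, so that $R_d=R$, and call $S_1,\dots,S_d$ a \emph{standard tuple} for $(R,S)$. If $R$ is small then $|S_j|\le\rho-2$ for all $j<d$. If $R\ne I$ then some $S_j$ with $j<d$ is short.

For every standard tuple, $R_1,\dots,R_{d-1}$ are small. This is clear when $R\cup S$ is small. Otherwise
\[
|R\setminus S|>(d-1)(\rho-2)-\rho\ge2(d-1)^2,
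\]
so each $S_i$ with $i<d$ has at least $2(d-1)$ elements outside $R_i$.

\emph{First step.} Fix $p$. For short $S$ let $\eta(R,S)$ be the coefficient of $v_{p,S}$ in $\xi_{p,R}$. When all $S_i$ are short, \eqref{Pol} gives
\begin{equation}\label{Eta}
\sum_{i=1}^d\eta(R_i,S_i)=0 .
\end{equation}
We claim that $\eta(R,S)=0$ for small $R$ and short $S$. For such a pair we have two rules.
\begin{itemize}
\item[(a)] If $\nu\in R\setminus S$ and $S\cup\{\nu\}$ is short, then $\eta(R,S\cup\{\nu\})=\eta(R,S)$. Indeed, add $\nu$ to the first $d-1$ sets of a standard tuple. Adding $\nu$ to $S_d$ then changes only the last term of \eqref{Eta}.
\item[(b)] If $\nu\in S\setminus R$, then $\eta(R\cup\{\nu\},S)=\eta(R,S)$. Indeed, add $\nu$ to the set $S_1$ of a standard tuple. The first term of \eqref{Eta} is unchanged by (a), and the terms with $1<i<d$ are unchanged because $\nu\in R_i$.
\end{itemize}
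Fix the union $Q=R\cup S$. By (b), $\eta(R,S)$ does not depend on the small set $R$: compare with $R=Q\setminus S$ if $S\ne Q$, and with $R=Q$ if $S=Q$. The subsets $S\subseteq Q$ that occur are those with
\[
\max\{1,|Q|-(d-1)(\rho-2)\}\le|S|\le\min\{|Q|,\rho-1\}.
\]
Unless $|Q|=1$, this range contains at least two integers. So these sets are connected by adding and removing single elements, and (a), with $R=Q\setminus S$, shows that $\eta$ takes the same value on all of them. For a standard tuple, \eqref{Eta} says that $d$ times this value is zero. This proves the claim.

\emph{Second step.} Let $R$ be small, and let $S$ and $w_d\in A_S^*$ be arbitrary. Take a standard tuple, and for $j<d$ let $w_j$ be the coordinate functional of $v_{p,S_j}$. The terms of \eqref{Pol} with $i<d$ vanish by the first step, so $w_d(\xi_{p,R})=0$. Hence $\xi_{p,R}=0$ for all small $R$.

\emph{Third step.} For arbitrary $R$ and $S$, a standard tuple now gives
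\[
\sum_pw_d(\xi_{p,R})\prod_{j<d}w_j(v_{p,S_j})=0 .
\]
If $R\ne I$, a short $S_j$ allows us to choose $w_1,\dots,w_{d-1}$ so that the product is nonzero for just one prescribed $p$. If $R=I$, the part containing $1$ allows the same among the $p\in P$. Hence all $\xi_{p,R}$ vanish.
\end{proof}

\begin{lemma}\label{Closed}
Every form is carried by some carrier.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{Gate} to the given form, and put $F:=\sum y_i^d$. Let $B\supseteq A$ have large dimension $m$. We shall find a regular decomposition $-F=z_1^d+\cdots+z_l^d$ in $B$ such that
\[
K:=\left\{c\in\C^l:\sum c_iz_i^{d-1}\in U\right\}
\]
has dimension at most $m$. Then $U':=U+\Span{z_1^{d-1},\dots,z_l^{d-1}}$ has dimension at least $k-e+l-m$. The assertion follows from Lemma~\ref{Step}, applied to a sum of $k+l$ powers of variables, evaluated at the $y_i+\alpha_i$ and the $z_i$.

Start with a regular decomposition of $-F$ of length $k_0:=2\grk(m,d)$, which is asymptotic to $\frac2d\dim S^{d-1}B$. For large $m$ we have
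\[
k_0\ge\grk(m,d-1),\qquad3k_0+\dim U+\dim S^{d-2}B<\dim S^{d-1}B .
\]
Let $\kappa_l$ be the general, hence minimal, value of $\dim K$ on $Y_l$. A general initial point shows that $\kappa_{2k_0}\le k_0$. So there is $l$ with $2k_0\le l\le3k_0$ and $\kappa_{l+1}\ge\kappa_l$. Take a general point of $Y_l$, and rescale it so that all $\lambda_i=1$.

Let $J\subset S^{d-1}B^*$ be the annihilator of $U'$, viewed as a space of polynomial functions on $B$ vanishing at the $z_i$. Since $\dim J>\dim S^{d-2}B$, its elements have no common factor. Moreover, no $z_i$ is a singular point of all $w\in J$. Otherwise, by Lemma~\ref{Sym}, every $z_i$ would be. But the last $l-k_0\ge\grk(m,d-1)$ points are general, so by Terracini's lemma no nonzero form of degree $d-1$ is singular at all of them.

Fix $c\in K$, and let $v\in B$ be a point at which not all of $J$ vanishes. Appending $(0,v)$ gives a point of $Y_{l+1}$ with $\dim K=\kappa_l\le\kappa_{l+1}$. Hence the spaces $K$ form a vector bundle near it. If $\dot z\in B^l$ satisfies
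\[
\tau(\dot z):=d\sum z_i^{d-1}\dot z_i\in\Span{v^d},
\]
then $\dot z$, together with a suitable variation of $\lambda_{l+1}$, is tangent to a curve in $Y_{l+1}$. Extend $(c,0)$ along that curve, differentiate the condition defining $K$, and pair with $w\in J$. This gives
\[
\beta(\dot z)(w):=\sum_{i\le l}c_i\,\mathrm dw_{z_i}(\dot z_i)=-\dot c_{l+1}w(v).
\]
So $\beta(\dot z)\in J^*$ is proportional to evaluation at $v$.

Varying $v$, we see that $\beta$ vanishes on the kernel of the surjective map $\tau$. Thus for each $w\in J$ there is a polynomial function $g_w$ of degree $d$ on $B$ with $\beta(\dot z)(w)=\sum_i\mathrm d(g_w)_{z_i}(\dot z_i)$. Taking $\tau(\dot z)=v^d$, the proportionality gives $g_ww'=g_{w'}w$ for all $w,w'\in J$. As $J$ has no common factor, $g_w=bw$ for a single $b\in B^*$. Since $w(z_i)=0$, we get $c_i\,\mathrm dw_{z_i}=b(z_i)\,\mathrm dw_{z_i}$ for all $w$. Hence $c_i=b(z_i)$ for all $i$, and $\dim K\le m$.
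\end{proof}

We now connect many copies of the following form in nine variables:
\[
\Omega:=x^d+\sum_{i=1}^4\left(u_i^d+{u'_i}^d+x(u_i+u'_i)^{d-1}\right).
\]

\begin{definition}
Let $\mathcal C\subset\C$ be finite. A form $\Psi(x_1,\dots,x_e)$ has \emph{size at most $L$ over $\mathcal C$} if there is a sequence of at most $L$ linear forms such that:
\begin{itemize}
\item it begins with $x_1,\dots,x_e$,
\item each later term is $cl+c'l'$, with $l,l'$ earlier terms and $c,c'\in\mathcal C$,
\item $\Psi$ is the sum of the $d$-th powers of some of the terms.
\end{itemize}
\end{definition}

\begin{lemma}\label{Circuit}
For every finite $\mathcal C$ there are a space $Q$ and a form $H\in S^dQ$ with the following property. Let $\Gamma\subset E$ be free, let $(B,U)$ carry $\Omega^{\oplus|\Gamma|}\oplus(-H^\Gamma)$, and let $e\le|\Gamma|/8$. Then there is a carrier $(Q\otimes E,U')$, with $\sigma(U')=0$ and $\dim U'\le2|\Gamma|\dim Q$, such that $(B\oplus(Q\otimes E),U\oplus U')$ carries \emph{every} form in $e$ variables of size at most $|\Gamma|/8$ over $\mathcal C$.
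\end{lemma}
\begin{proof}
We first turn a sequence of length $L\le|\Gamma|/8$ for $\Psi$ into a linear system. Take an unknown for each term. To each term attach a chain of successive copies, with equations $x'=x$: one copy for each time the term is used, and at least one in any case. Write the equation defining each term so that every use refers to its own copy. This takes at most $4L$ unknowns. For each unknown $x$ other than the selected terms, add an unknown $x'$ with equation $x'=\zeta x$. Finally, add unknowns with equation $x'=0$ until there are $|\Gamma|$ in all.

We obtain $|\Gamma|-e$ independent equations, each with at most three terms. On the solution space, which is parametrized by $x_1,\dots,x_e$, the sum of the $d$-th powers of all unknowns is $\Psi$. Each unknown occurs with nonzero coefficient between one and four times. Splitting a term into equal parts, we make it occur exactly four times. Each equation then has at most twelve terms, and their coefficients lie in a finite set $\mathcal C'\subset\C\setminus\{0\}$ that depends only on $\mathcal C$.

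Choose numbers $c_\nu$ such that the list of the $c_\nu^{d-1}$ contains each element of $\mathcal C'$ twelve times. Let $Q$ have a basis consisting of a vector $b$ and vectors $q_\nu$. Put
\[
q'_\nu:=c_\nu b-q_\nu,\qquad H:=\sum_\nu\left(q_\nu^d+{q'_\nu}^d\right).
\]
The squares of the vectors $b,q_\nu,q'_\nu$ are independent, so each of these points is separated from the others by a quadric. Multiples of the squares of these quadrics show that the spaces $b^{d-1}Q$, $q_\nu^{d-1}Q$, ${q'_\nu}^{d-1}Q$ are independent.

Fix $\Gamma'\subseteq\Gamma$ with $|\Gamma|-e$ elements. Let $U'$ be spanned by the $(d-1)$-th powers of
\[
q_\nu\otimes\gamma,\quad q'_\nu\otimes\gamma\quad(\gamma\in\Gamma),\qquad b\otimes\gamma\quad(\gamma\in\Gamma').
\]
By Lemma~\ref{Segre} these powers are independent and $\sigma(U')=0$. Note that $U'$ does not depend on $\Psi$.

Write the equations as $l_\gamma=0$, $\gamma\in\Gamma'$. To each term of $l_\gamma$ assign a different pair $(q_\nu\otimes\gamma,q'_\nu\otimes\gamma)$, with $c_\nu^{d-1}$ equal to the coefficient of the term. To each unknown assign a copy of $\Omega$, in which we replace $x$ by the unknown and the four pairs $(u_i,u_i')$ by the pairs assigned to its four occurrences. For each unassigned vector $q_\nu\otimes\gamma$ or $q'_\nu\otimes\gamma$, add to the carried form the $d$-th power of a new variable, and replace that variable by the vector. Evaluate $-H^\Gamma$ at the basis of $Q\otimes E$. The total is
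\[
\sum_{x\text{ unknown}}x^d+\sum_{\gamma\in\Gamma'}l_\gamma\cdot(b\otimes\gamma)^{d-1},
\]
which equals $\Psi$ on the solution space.

When all unknowns are zero, the partial derivatives of the enlarged form span $U'$, because the $l_\gamma$ are independent. The enlarged form has $\dim U'+\dim(Q\otimes E)+e$ variables. So Lemma~\ref{Step} applies.
\end{proof}

Each copy of $\Omega$ supplied by Lemma~\ref{Closed} adds a constant to $\dim B$ and to $\sigma(U)$. Example~\ref{Orbit} lets a few copies produce many more without new syzygies.

\begin{proposition}\label{Universal}
Fix a finite $\mathcal C\subset\C$. For all large $n$ and all $e\le n^{d-5}$ there is a carrier $(B,U)$ that carries every form in $e$ variables of size at most $n^{d-5}$ over $\mathcal C$, and satisfies, uniformly in $e$,
\[
\dim B=o(n),\qquad\sigma(U)=o(n),\qquad\dim U=O(n^{d-4}).
\]
\end{proposition}
\begin{proof}
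Apply Lemma~\ref{Gate} to $\Omega$, obtaining $(A,U_0)$, $y_i$, $\alpha_i$ and $F:=\sum_{i\le k}y_i^d$. Let $H$ be given by Lemma~\ref{Circuit} for $\mathcal C$. For $\Gamma=\Gamma_a$ put
\[
\Theta(a,\mathcal C):=(-F^\Gamma)\oplus(-H^\Gamma).
\]
Both summands are sums of boundedly many forms obtained from $-G_a$ by substitutions $x\mapsto y\otimes x$, with $y$ a fixed vector. So $\Theta(a,\mathcal C)$ has size $O(a^4)$ over a finite set $\mathcal C^+$ that does not depend on $a$.

Suppose that $(B,U)$ carries $\Theta(a,\mathcal C)$. Add the $d$-th powers of $k|\Gamma|$ new variables and evaluate them at $y_i\otimes\gamma+\alpha_i(x^\gamma)$, where the $x^\gamma$ are disjoint sets of nine variables. Evaluate $-F^\Gamma$ at the basis of $A\otimes E_a$, and keep the variables of $-H^\Gamma$ as new variables. The total is $\Omega^{\oplus|\Gamma|}\oplus(-H^\Gamma)$. By Lemma~\ref{Segre}, $\dim U_0^\Gamma\ge(k-9)|\Gamma|$ and $\sigma(U_0^\Gamma)=0$. So we can apply Lemma~\ref{Step} with the carrier $(A\otimes E_a,U_0^\Gamma)$, and then Lemma~\ref{Circuit}.

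For any given number of variables, this yields one carrier for all forms of size at most $a^{d-4}/8$ over $\mathcal C$. In passing to it, $\dim B$ grows by $O(a)$, $\dim U$ grows by $O(a^{d-4})$, and $\sigma$ does not change.

We use this twice, with $a_1:=\lfloor n^{1/8}\rfloor$ and $a_2:=\lfloor n/\log n\rfloor$. The form $\Theta(a_1,\mathcal C^+)$ has size at most $L/8$ over $\mathcal C^{++}$, for an integer $L=O(n^{1/2})$. Apply Lemma~\ref{Circuit} to $\mathcal C^{++}$, with $\Gamma$ a basis of $\C^L$. The form required there is a direct sum of $L$ copies of a fixed form, so Lemma~\ref{Closed} supplies a carrier for it. We obtain a carrier for $\Theta(a_1,\mathcal C^+)$ with $\dim B$, $\dim U$ and $\sigma(U)$ all $O(n^{1/2})$.

Since $a_2^4=o(a_1^{d-4})$, the first passage gives a carrier for $\Theta(a_2,\mathcal C)$. Since $n^{d-5}=o(a_2^{d-4})$, the second gives the required carrier.
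\end{proof}

\section{General Translates of a Subspace}\label{Tra}

From now on $\dim V=n$ and $\dim S^dV=N$. We shall fill most of $S^dV$ with translates of one subspace, keeping them independent of a much larger given subspace. The starting point is a well-known averaging inequality.

\begin{lemma}\label{Average}
Let a connected reductive group act irreducibly on a space $E$, and let $P,T\subseteq E$ be subspaces. For general $g$ in the group,
\[
\dim(gP\cap T)\le\dim P\cdot\dim T/\dim E .
\]
\end{lemma}
\begin{proof}
Take a Hermitian metric invariant under a maximal compact subgroup, and let $\Pi_P,\Pi_T$ be the orthogonal projections. For $g$ in that subgroup, $\dim(gP\cap T)\le\operatorname{tr}(g\Pi_Pg^{-1}\Pi_T)$. By Schur's lemma the mean of the trace is the stated bound. We conclude by semicontinuity.
\end{proof}

In the rest of this section, $A\subset V$ has dimension $a\le n/(2d)$, and $U\subseteq S^{d-1}A$ is nonzero with $\sigma(U)=0$. We put $P:=UV$ and $q:=\dim P=n\dim U$. For such a space the inequality can be improved.

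\begin{lemma}\label{Strict}
If a subspace $W\subseteq S^dV$ meets every $\GL(V)$-translate of $P$ in dimension at least $\delta>0$, then
\[
\frac{N-\dim W}N\le\left(1-\frac1{2n}\right)\left(1-\frac\delta q\right).
\]
\end{lemma}
\begin{proof}
The hypothesis defines a closed invariant subset of a Grassmannian, so by Borel's fixed point theorem we may assume that $W$ is fixed by a Borel subgroup. Thus $W$ is spanned by monomials in $x_1,\dots,x_n$, and the set $\mathcal M$ of the other monomials is closed under replacing a variable by one of smaller index. We may assume $A=\Span{x_1,\dots,x_a}$. Put $A':=\Span{x_{a+1},\dots,x_n}$ and $n':=n-a$.

Let $\pi_j$ be the proportion of the monomials of $S^{d-j}A\cdot S^jA'$ that lie in $\mathcal M$. We claim that $\pi_0\ge\pi_1\ge\dots\ge\pi_d$. Take a uniformly random monomial $\mu\nu$, with $\nu$ of degree $j+1$ in $A'$. Delete a uniformly random factor of $\nu$. Multiply $\mu=\prod x_i^{\mu_i}$ by $x_i$, $i\le a$, with probability $(\mu_i+1)/(\deg\mu+a)$. The result is uniformly distributed, and membership in $\mathcal M$ is preserved. This proves the claim.

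Apply Lemma~\ref{Average} for the group $\GL(A)\times\GL(A')$ to the two summands of $P=UA\oplus UA'$. We get
\begin{equation}\label{Levi}
1-\frac\delta q\ge\pi_1+\frac an(\pi_0-\pi_1).
\end{equation}
In particular $\pi_1<1$. Let $b$ be the number of indices $i>a$ with $x_a^{d-1}x_i\in\mathcal M$. Then $b\le\pi_1n'<n'$, and a monomial of $\mathcal M$ in $S^dA'$ involves only these $b$ variables. Hence
\[
\pi_d\le\frac{b(b+1)}{n'(n'+1)}\le\pi_1\left(1-\frac1n\right).
\]
Since $a\le n/(2d)$, we have $\dim S^dA'\ge N/2$ and $\dim S^dA\le aN/(2n)$. Therefore
\[
\frac{|\mathcal M|}N\le\pi_1+\frac a{2n}(\pi_0-\pi_1)-\frac{\pi_1}{2n},
\]
and the statement follows from \eqref{Levi}.
\end{proof}

The next proof uses the stationarity argument of {\AA}dlandsvik \cite{A}, which Blomenhofer and Casarotti \cite{BC} developed for irreducible representations. Lemma~\ref{Strict} is what allows an arbitrary subspace $T$ to be present at no loss.

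\begin{proposition}\label{Pack}
Let $T\subset S^dV$ satisfy $\dim T<N/(2n)$ and $\dim T+\ell q+q^2\le N$. Then for general $g_1,\dots,g_\ell\in\GL(V)$ the sum $T+g_1P+\cdots+g_\ell P$ is direct.
\end{proposition}
\begin{proof}
For general $g_1,g_2,\dots$ put $\Sigma_j:=T+\sum_{i\le j}g_iP$ and $\delta_j:=\dim(g_jP\cap\Sigma_{j-1})$. The sequence $\delta_j$ is nondecreasing. For $j\le\ell+q$ the space $\Sigma_{j-1}$ is proper, so it does not contain a general translate of $P$, and $\delta_j<q$. Suppose that $\delta_\ell>0$. Then $\delta_j=\delta_{j+1}=:\delta$ for some $j$, with $0<\delta<q$.

Among $j+1$ general translates, consider the intersection of $g_iP$ with the sum of $T$ and the other $j$. It does not change when any one of those $j$ is omitted. So it is independent of each $g_l$ with $l\ne i$, and it is a rational function $K(g_i)$ of $g_i$ alone. Let $W$ be the span of $T$ and of all $K(g)$ with $g$ general. Then $W$ is contained in the sum of $T$ and any $j-1$ general translates.

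Suppose that $\sum_{i\le j}p_i\in W$, with $p_i\in g_iP$. Omitting the $i$-th translate, we see that $p_i\in K(g_i)$ for each $i$. Thus the $g_iP$ with $i\le j$ are independent modulo $W$, with images of dimension $q-\delta$. Since $W\subseteq\Sigma_j$, it also follows that $W=T+\sum_{i\le j}K(g_i)$. With $w:=N-\dim W$ we obtain
\[
j(q-\delta)\le w,\qquad N-\dim T\le w+j\delta\le\frac{wq}{q-\delta}.
\]
Hence $w/N>(1-\frac1{2n})(1-\frac\delta q)$, contrary to Lemma~\ref{Strict}.
\end{proof}

\section{Maximum Rank and Maximum Open Rank}\label{Max}

We say that a subspace $T\subseteq S^dV$ is \emph{good} for $f$ if $gf\in T$ and $T+\gl(gf)=S^dV$ for some $g\in\GL(V)$.

\begin{lemma}\label{Integer}
Let $n$ be large. Let $T_\pi$ be the image of a linear map $\C^D\to S^dV$ whose entries are polynomials of degree at most $d$ in $\pi\in\C^M$. If some $T_\pi$ is good for $f$, then $T_\pi$ is good for $f$ for some $\pi$ with integer coordinates between $0$ and $2^{n^3}$.
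\end{lemma}
\begin{proof}
Let $T_{\pi_0}$ be good, with group element $g_0$. Restricting the source, we may assume that the linear map is injective at $\pi_0$. Then $c:=N-D\le n^2$. Choose a maximal minor $\mu(\pi)$ that is nonzero at $\pi_0$. Where $\mu\ne0$, the condition $gf\in T_\pi$ is the vanishing of $c$ bordered minors $p_i(\pi,g)$, of degree at most $2dN$. Choose a $c$-dimensional affine space $\Lambda\subseteq\End V$ through $g_0$ such that the Jacobian determinant $\mathcal J$ of the $p_i$ along $\Lambda$ is nonzero at $(\pi_0,g_0)$. The equations
\[
p_1=\dots=p_c=0,\qquad\theta\,\mu\,\mathcal J\det g=1
\]
in $(\pi,g,\theta)\in\C^M\times\Lambda\times\C$ define a nonempty variety that is \'etale over $\C^M$. For every $\pi$ in its image, $T_\pi$ is good.

By B\'ezout's inequality, an irreducible component $Y$ has degree $\Delta\le2^{O(n^2\log n)}$. Projecting $Y$ onto hypersurfaces in $\C^M\times\C$, we see that each of the last $c+1$ coordinates satisfies on $Y$ a nonzero polynomial equation over $\C[\pi]$, of total degree at most $\Delta$. The product of the leading coefficients is a nonzero polynomial in $\pi$ of degree at most $(c+1)\Delta<2^{n^3}$. Where it does not vanish, $Y\to\C^M$ is finite and dominant, hence surjective. And it cannot vanish on the whole grid in the statement.
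\end{proof}

\begin{proposition}\label{Regular}
For all sufficiently large $n$, every $f\in S^dV$ has a regular decomposition of length
\[
r:=\left\lceil\frac{N+s(f)}n+\frac1{2d}\right\rceil .
\]
In particular, it has one of length at most $N/n+n+2$.
\end{proposition}
\begin{proof}
\emph{The numbers.} Let $a:=\lfloor n^{10/(d-4)}\rfloor$, so that $|\Gamma_a|\sim n^{10}$ and $a^4=o(n)$. Regard $E_a$ as a subspace of $V$ and put $P:=\sum_{\gamma\in\Gamma_a}\gamma^{d-1}V$. By Lemma~\ref{Segre}, with $\dim A=1$, this space is of the kind considered in Section~\ref{Tra}, and $q=n|\Gamma_a|$. Set
\[
K:=q^2+rn-N,\qquad h:=Kn,\qquad J:=K+n^2+n .
\]
Then $K$ and $J$ are $O(n^{22})$.

Let $(B,U)$ be given by Proposition~\ref{Universal} for $e=n+h$ and for a finite set $\mathcal C$, depending only on $d$, which is specified below. Put $m:=\dim B$. Define integers $\ell\ge0$ and $0\le k<|\Gamma_a|$ by
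\begin{equation}\label{Count}
r=\dim U+m+n+h+\ell|\Gamma_a|+k .
\end{equation}
Then $\ell=O(n^{d-11})$.

Embed $B$ in $V$. Choose a basis $x_1,\dots,x_n$ of $V$ such that $B=\Span{x_1,\dots,x_m}$ and $x_j^{d-1}\in U$ for $j\le m$. Put
\[
t_0:=\sum_{j\le m}x_j^{d-1}x_{m+j}\in UV,\qquad U^+:=U\oplus\Span{x_j^{d-2}x_{m+j}:j\le m}.
\]
We claim that $\sigma(U^+)\le2\sigma(U)+m$, so that $\sigma(U^+)=o(n)$. In a syzygy of $U^+$, let $l_j\in V$ be the coefficient of $x_j^{d-2}x_{m+j}$. The terms of degree two in $x_{m+1},\dots,x_n$ give $l_j\in B$. Those of degree one give $x_j^{d-2}l_j\in U$. Then
\[
\sum_j\left(x_j^{d-2}l_j\otimes x_j-x_j^{d-1}\otimes l_j\right)
\]
is a syzygy of $U$, which vanishes only if $l_j\in\Span{x_j}$ for all $j$. So the possible tuples $(l_j)$ form a space of dimension at most $\sigma(U)+m$. The syzygies with all $l_j=0$ are those of $U$, and the claim follows.

\emph{A family of subspaces.} Let $\pi$ consist of the coordinates of linear maps $g_1,\dots,g_\ell:E_a\to V$, of vectors $z_1,\dots,z_k\in V$, and of vectors $u_{ij}\in V$ with $i\le h$, $j\le J$. Let $Z$ be the list of the $z_i$ and of all $g_i\gamma$ with $\gamma\in\Gamma_a$. Put
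\[
\phi_i:=\sum_{j\le J}u_{ij}^{d-1},\qquad T_\pi:=U^+V+\sum_{i\le h}\phi_iV+\sum_{z\in Z}z^{d-1}V .
\]
The $\phi_i$ are thus arbitrary forms of degree $d-1$ and rank at most $J$.

\emph{Some member is good for $f$.} Consider the $n$ forms
\[
\psi_j:=x_j^{d-2}x_n\quad(j<n),\qquad\psi_n:=-\sum_{j<n}x_j^{d-1},
\]
each of rank at most $n$. In a linear syzygy the coefficient of $\psi_n$ must be a multiple of $x_n$. It follows that $\sum\psi_jx_j=0$ is the only one up to scale, and $\sum\psi_jV$ has dimension $n^2-1$.

Choose general $g_0\in\GL(V)$ and general $z_1,\dots,z_k$. Let the $\phi_i$ consist of $K$ blocks, each a general translate of $(\psi_1,\dots,\psi_n)$. The space $\gl(g_0f)$, the $K$ spaces generated by the blocks, and the spaces $z_i^{d-1}V$ have dimension at most $n^2$ each. Their sum $T$ with $U^+V$ has dimension $O(n^{d-3})$, which is less than $N/n^2$. By repeated use of Lemma~\ref{Average}, this sum is direct. So \eqref{Count} gives
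\[
\dim T+\ell q=rn-K-\sigma(U^+)-s(f)=N-q^2-\sigma(U^+)-s(f).
\]
By Proposition~\ref{Pack} the sum remains direct when $\ell$ general translates of $P$ are added. We have found $\pi_0$ such that $T_{\pi_0}+\gl(g_0f)$ has codimension $q^2+\sigma(U^+)+s(f)$. This is less than $K$, because $rn-N\ge s(f)+n/(2d)$ and $\sigma(U^+)=o(n)$.

Choose $d$-th powers $f_1,\dots,f_{K-1}$ that span $S^dV$ modulo $T_{\pi_0}+\gl(g_0f)$. Since $T_{\pi_0}$ has codimension at most $K+n^2$, we can also choose $f_K\equiv g_0f$ modulo $T_{\pi_0}$, of rank at most $K+n^2$. Then $T_{\pi_0}+\Span{f_1,\dots,f_K}$ is good for $f$.

We now trade the syzygy of each block for one of the $f_i$. Write the $i$-th block as $(\psi_{i1},\dots,\psi_{in})$, with $\sum_j\psi_{ij}x_j^{(i)}=0$ for a basis $x^{(i)}_1,\dots,x^{(i)}_n$ of $V$. Replace $\psi_{ij}$ by
\[
\psi_{ij}+\varepsilon\,\partial f_i/\partial x^{(i)}_j ,
\]
which has rank at most $J$. For $\varepsilon\ne0$ the resulting member of the family contains every $f_i$, by Euler's formula. It is therefore the image of a linear map that converges, as $\varepsilon\to0$, to a linear map $\tau$ onto $T_{\pi_0}+\Span{f_1,\dots,f_K}$. The map $(w,g)\mapsto\tau(w)-gf$ has a zero with $g=g_0$ at which it is a submersion. Such a zero persists, so the member is good for small $\varepsilon\ne0$.

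\emph{Realizing a good member.} By Lemma~\ref{Integer} we may take a good $T_\pi$ such that the coordinates of $\pi$ are integers between $0$ and $2^{n^3}$. Consider the following form in $x_1,\dots,x_n$ and $h$ more variables $y_1,\dots,y_h$:
\[
\Psi:=-t_0-\sum_{i\le\ell}g_iG_a-\sum_{i\le k}z_i^d+\sum_{i\le h}\sum_{j\le J}u_{ij}^{d-1}y_i .
\]
The number of coordinates of $\pi$ is
\[
n(\ell\dim E_a+k+hJ)=O(n^{d-9}+n^{46})=O(n^{d-9}).
\]
By doubling and adding, we obtain the $z_i$, the $u_{ij}$ and the images under the $g_i$ of the basis of $E_a$ in $O(n^{d-6})$ steps. In terms of these linear forms and the variables, $\Psi$ has $O(m+\ell a^4+k+hJ)=O(n^{d-10})$ monomials, with coefficients in a fixed finite set. Fix a power sum decomposition for each type of monomial and each coefficient. Let $\mathcal C$ consist of $0,1,2$ and the numbers occurring in these decompositions. Then $\Psi$ has size at most $n^{d-5}$ over $\mathcal C$, so $(B,U)$ carries it.

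By \eqref{Count}, the map
\[
UV\times V^n\times V^h\times V^{|Z|}\to S^dV,\qquad(t,v,y,w)\mapsto t+\Psi(v,y)+\sum_iw_i^d
\]
has cost at most $r$. It vanishes at $(t_0,x,0,Z)$. The image of its differential there contains $UV$, all $\phi_iV$, all $z^{d-1}V$ with $z\in Z$, and all $\partial_j(t_0+\sum_{z\in Z}z^d)V$. Hence it also contains $(\partial_jt_0)V=x_j^{d-2}x_{m+j}V$ for $j\le m$, and so it contains $T_\pi$. By Lemma~\ref{Cost} a translate of $f$, and therefore $f$ itself, has a regular decomposition of length $r$.
\end{proof}

It remains to treat forms with a large stabilizer. We show that they have rank below the generic one. Turning an identity between operators into a matrix product, as we do here, follows the pattern of the algorithm of Brent and Kung \cite{BK}. The maximal rank argument in the second case is standard for locally linearly dependent operators (see \cite{BS}).

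\begin{lemma}\label{Stab}
For every $\varepsilon>0$ there is $M$ with the following property. Let $n$ be large, and let $f\in S^dV$ essentially depend on $n$ variables, with $s(f)\ge M$. Then $f=f_0+f_1$, where for some $2\le j\le M^2$ the form $f_0$ depends on at most $n-j$ variables and $\rk f_1\le\varepsilon jn^{d-2}$.
\end{lemma}
\begin{proof}
Call a \emph{product} a form $ll'h$, with $l,l'$ linear. By \cite{BT}, $h$ is a sum of $O(n^{d-3})$ powers $z^{d-2}$, and each $ll'z^{d-2}$ is at most ternary. So a product has rank at most $Cn^{d-3}$, for some $C=C(d)$. Take $M=2^\kappa\ge2$ with $4C(7/8)^\kappa\le\varepsilon$.

Let $v_1,\dots,v_j\in V^*$ be independent. Complete them to a basis, with dual basis $x_1,\dots,x_n$, and let $f_0$ be obtained from $f$ by setting $x_1=\dots=x_j=0$. Then
\[
f-f_0-\sum_{i\le j}x_i\partial_{v_i}f\in(x_1,\dots,x_j)^2
\]
is a sum of $j^2$ products. So it suffices to choose the $v_i$, with $2\le j\le M^2$, such that $\sum x_i\partial_{v_i}f$ is a sum of at most $2(7/8)^\kappa jn$ products.

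View $f$ as a function on $V^*$. For $\xi\in\End V^*$ put $(D_\xi f)(u):=\mathrm df_u(\xi u)$. Choose an $M$-dimensional space $\mathfrak h=\Span{\xi_1,\dots,\xi_M}$ with $D_\xi f=0$ for all $\xi\in\mathfrak h$.

Suppose first that some nonzero $\xi\in\mathfrak h$ has rank $j\le M^2$. Then $\sum_{i\le j}l_i\partial_{v_i}f=0$, with independent linear forms $l_i$ and independent $v_i$. We have $j\ge2$, because $f$ essentially depends on $n$ variables. The $l_i$ form a regular sequence, so each $\partial_{v_i}f$ lies in $(l_1,\dots,l_j)$. Thus $j^2$ products suffice.

Suppose now that there is no such $\xi$. We choose $u_1,\dots,u_M\in V^*$ successively so that all $\xi_iu_k$ are independent. Let $Y$ be the span of the vectors already obtained, so that $\dim Y\le M^2-M$. Choose $u$ maximizing the rank of $\mathfrak h\to V^*/Y$, $\xi\mapsto\xi u$. If $\xi$ is in the kernel, then $\xi u'\in Y+\mathfrak hu$ for every $u'$, since otherwise a general $u+\lambda u'$ would give a larger rank. So $\xi$ has rank at most $M^2$, and is zero. This completes the choice.

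Take the $j=M^2$ vectors $\xi_iu_k$ as the $v$'s, with dual variables $x_{ik}$. Differentiating $D_\xi f=0$ along $u$ gives $\partial_{\xi u}f=-D_\xi\partial_uf$. Writing $D_{\xi_i}=\sum_{p\le n}l_{ip}\partial_p$, we get
\[
\sum_{i,k}x_{ik}\,\partial_{\xi_iu_k}f=-\sum_{i,k,p}x_{ik}\cdot l_{ip}\cdot\partial_p\partial_{u_k}f .
\]
Split the range of $p$ into $\lceil n/M\rceil$ groups of size at most $M$. Each group contributes the trace of a product of three $M\times M$ matrices, two of them with linear entries. By Strassen's theorem \cite{S}, this trilinear form has tensor rank at most $7^\kappa$. So $\lceil n/M\rceil7^\kappa\le2(7/8)^\kappa jn$ products suffice.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{Main}
For every $d\ge60$ there is $n_0$ such that the following holds for all $n\ge n_0$, with $N=\binom{n+d-1}d$.
\begin{itemize}
\item If $n\nmid N$, then $\rk(n,d)=\lceil N/n\rceil$ and $\Ork(n,d)=\lceil N/n\rceil+1$.
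\item If $n\mid N$, then $N/n\le\rk(n,d)\le N/n+1\le\Ork(n,d)\le N/n+2$.
\end{itemize}
\end{theorem}
\begin{proof}
By \eqref{Frac}, $N/n$ is an integer multiple of $1/d$. By a dimension count, a general form has no decomposition shorter than $r:=\lceil N/n\rceil$, and its decompositions of length $r$ form a variety of dimension at most $rn-N\le n-n/d<n-1$. Their summands are therefore confined to a proper closed subset of $\Ps V$. This gives $\rk(n,d)\ge r$ and $\Ork(n,d)\ge r+1$.

For the upper bounds, take $M$ from Lemma~\ref{Stab} for $\varepsilon:=1/(4\,(d+1)!)$, and let $n\ge2dM$. If $s(f)<M$, Proposition~\ref{Regular} gives a regular decomposition of length at most $\lceil N/n+1/d\rceil=\lfloor N/n\rfloor+1$. Lemma~\ref{Sym} then gives $\Ork f\le\lfloor N/n\rfloor+2$.

For the other forms we use fewer variables. By \eqref{Frac}, $N/n$ is a polynomial in $n$ with leading term $n^{d-1}/d!$. So Proposition~\ref{Regular} and Lemma~\ref{Sym} show that, for $1\le i\le M^2$ and large $n$, every form in $n-i$ variables has open rank at most
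\begin{equation}\label{Drop}
\frac Nn-\frac{i\,n^{d-2}}{d!}
\end{equation}
in those variables. In particular, $\rk f<N/n$ if $f$ does not essentially depend on $n$ variables.

Finally, let $f$ essentially depend on $n$ variables, with $s(f)\ge M$, and write $f=f_0+f_1$ as in Lemma~\ref{Stab}. Let $X\subsetneq\Ps V$ be closed. Adding a general linear form to the $n-j$ variables of $f_0$ gives a subspace not contained in $X$. So $f_0$ has a decomposition avoiding $X$, of length at most \eqref{Drop} with $i=j-1$. Every power $z^d$ is a combination of the powers of any $d+1$ distinct points of a line through $z$, and these can be taken outside $X$. So $f_1$ has a decomposition avoiding $X$ of length at most
\[
(d+1)\varepsilon jn^{d-2}\le\frac{(j-1)n^{d-2}}{2\,d!}.
\]
Hence $\rk f\le\Ork f<N/n$.
\end{proof}

\begin{remark}
The case $n\mid N$, which occurs for instance when $n$ and $d$ are coprime, remains open by one unit. A decomposition of length $N/n$ leaves no spare parameter, whereas the proof of Proposition~\ref{Regular} uses $o(n)$ of them. Moreover, a form with positive-dimensional stabilizer has no regular decomposition of that length. We have not tried to optimize the bound $d\ge60$ or to estimate $n_0$.
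\end{remark}

\end{document}
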